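\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[BGG complexes and equivariant K--homology]{BGG complexes and
equivariant K--homology;\\ an explicit $\gamma$--element for all complex
semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary complex semisimple Lie group $G$ with full flag manifold
$X$, we convert the BGG (Bernstein--Gelfand--Gelfand) complexes on $X$ into
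$G$--equivariant K--homology cycles. For simple groups of higher rank, this
was previously known only for $SL(3,\C)$. The construction interpolates
between the relative BGG complexes for all parabolic subgroups, using
quotients of logarithms of Casimir operators as parameters.

The result is an operator, given by a closed formula, on a finite sum of
unitary principal series representations. It has compact resolvent and
bounded commutators with smooth functions and with the elements of $G$. We
determine its class and obtain an explicit representative of Kasparov's
$\gamma$--element for $G$, and hence for all linear real semisimple groups.
As applications, we construct spectral triples for the actions of discrete
subgroups on $X$, and equivariant classes for relative BGG complexes on
correspondence spaces of curved parabolic geometries.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
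The resolutions of finite dimensional representations found in \cite{BGG}
are dual to complexes of invariant differential operators on flag manifolds.
Through \cite{CSS} and \cite{CD}, these BGG complexes became a central tool
in the theory of parabolic geometries. They compute the same cohomology as
the de Rham or the Dolbeault complex, but they are formed by completely
reducible bundles. This matters for analysis. The bundles of forms usually
have no invariant conformal class of Hermitian metrics, so the group does
not act unitarily on their sections in a natural way. For the irreducible
bundles over a full flag manifold, it does.

For this reason, BGG complexes have long been expected to provide models for
Kasparov's element $\gamma\in KK^G(\C,\C)$. This is the idempotent
introduced in \cite{Kas88} which governs the Novikov and Baum--Connes
conjectures for the subgroups of a semisimple group $G$. In real rank one,
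the idea was carried out for the Lorentz groups in \cite{Kas84} and, using
the Rumin complex, for $SU(n,1)$ in \cite{JK}. Julg's program for $Sp(n,1)$,
see \cite{Julg}, motivated further work on BGG complexes such as \cite{CHJ}.

Higher rank is of a different nature. BGG sequences are hypoelliptic in the
Heisenberg calculus by \cite{DH}, and this yields K--homology classes.
However, the group now rescales the directions of the simple roots
independently, and Goffeng has shown in \cite{Goffeng} that this approach
fails to give \emph{equivariant} classes. To our knowledge, the only simple
group of higher rank for which the problem has been solved is $SL(3,\C)$,
which was treated by Yuncken in \cite{Yuncken}. (A quantum version is in
\cite{VY}.) He replaced the BGG operators by intertwiners between unitary
principal series and glued these with an operator partition of unity coming
from Kasparov's technical theorem. The analysis there rests on
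Gelfand--Tsetlin bases, and the gluing is specific to the six elements of
the Weyl group.

\medskip

In this article we solve the problem for all complex semisimple groups. Our
starting point is the theory of relative BGG sequences of \v Cap and
Sou\v cek, see \cite{CS}. It shows that every intermediate parabolic
subgroup decomposes a BGG complex into relative BGG complexes. We use all
these decompositions at once, as the restrictions of a single family of
complexes to the faces of an orthant. The coordinates of the orthant are
then replaced by the operators
$$
M_i=\frac{\log(2+\Delta_i)}{\log(2+\Delta)} .
$$
Here $\Delta$ is the Casimir operator of a maximal compact subgroup and
$\Delta_i$ is the one of the copy of $SU(2)$ given by the $i$th simple root.
The outcome is a closed formula for an unbounded equivariant cycle, which is
new for $SL(3,\C)$ as well.

Section \ref{2} contains the algebraic part. The main observation is
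Proposition \ref{prop2.3}, by which the interpolating family is exact away
from the origin. We also recall the relation between BGG operators and
intertwiners. Its use in this context, together with a shift by the weight
$\rho$, is taken from \cite{Yuncken}.

The analysis is done in Section \ref{3}. We prove in Proposition
\ref{prop3.3} that operators of order zero along one of the fibrations of
the flag manifold preserve a small amount of regularity along each of the
others. The argument uses the iteration method of Christ \cite{Christ} and
of Ricci and Stein \cite{RS}, and the result is close to Street's theory of
multi--parameter Sobolev spaces \cite{Street}. We include a direct proof,
which is the same for all root systems. Taking logarithms converts this
estimate into the properties of the $M_i$ stated in Theorem \ref{thm3.5}.
For a single conformal structure, the use of logarithms to obtain bounded
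commutators is known from \cite{GMR}.

The main results are in Section \ref{4}. Theorem \ref{thm4.1} constructs the
equivariant cycles. Theorem \ref{thm4.2} determines their classes and shows
that trivial coefficients lead to $\gamma$. In Section \ref{5}, we discuss
an example, subgroups of $G$, and correspondence spaces of curved
geometries.

We should point out the limits of these results. The existence of the
classes in question follows abstractly from \cite{Kas88}, and what we prove
is that the BGG complexes represent them. We do not obtain new cases of the
Baum--Connes conjecture. Real groups are treated through their action on a
complex flag manifold, not on the real one.

\section{BGG complexes on the flag manifold}\label{2}
We first describe the BGG complexes in the compact picture. Then we separate
two ingredients of their differentials, namely the combinatorics of the
Bruhat order and the intertwining operators.

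\subsection{The setup}\label{2.1}
Let $G$ be a connected, simply connected, complex semisimple Lie group with
Iwasawa decomposition $G=KAN_+$. Let $B=TAN_+$ be the corresponding Borel
subgroup and put $X=G/B=K/T$. We denote by $\alpha_1,\dots,\alpha_r$ the
simple roots, by $\rho$ half the sum of the positive roots, and by $W$ the
Weyl group with simple reflections $s_i$ and length function $\ell$. Each
$\alpha_i$ determines a subgroup $K_i\cong SU(2)$ of $K$, a parabolic
subgroup $P_i\supset B$, and a $G$--equivariant fibration $p_i:X\to G/P_i$
with fiber $\C P^1$.

The complexification of the Lie algebra of $K$ acts on $C^\infty(K)$ by left
invariant vector fields. We choose simple root vectors $e_i$ in it and view
them as such operators. For an integral weight $\mu$, let $E_\mu\to X$ be
the Hermitian line bundle whose sections are the functions on $K$ with
$u(kt)=e^\mu(t)u(k)$ for $t\in T$. Its space of $L^2$--sections is
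\begin{equation}\label{PW}
H_\mu=\textstyle\bigoplus_V V^*\otimes V_\mu\subset L^2(K),
\end{equation}
where $V$ runs through the irreducible representations of $K$ and $V_\mu$ is
the weight space. Writing $g^{-1}k=\kappa an$ according to the Iwasawa
decomposition, we put
$$
(g\cdot u)(k)=u(\kappa),\qquad (\pi(g)u)(k)=a^{-2\rho}u(\kappa).
$$
Then $\pi$ is a unitary principal series representation on $H_\mu$. A smooth
section $f$ of $E_\nu$ defines a multiplication operator
$H_\mu\to H_{\mu+\nu}$, and $\pi(g)f=(g\cdot f)\pi(g)$.

\subsection{The BGG complex}\label{2.2}
Fix a dominant integral weight $\lambda$, let $\mathbb V^\lambda$ be the
irreducible representation with this highest weight, and put
$\Lambda=\lambda+\rho$ and $w\cdot\lambda=w\Lambda-\rho$. Given $w\in W$ and
an expression $w'=s_{i_k}\cdots s_{i_1}w$, define integers
\begin{equation}\label{exponents}
m_a=\langle s_{i_{a-1}}\cdots s_{i_1}w\Lambda,\alpha_{i_a}^\vee\rangle,
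\qquad a=1,\dots,k.
\end{equation}
If $w=1$ and the expression is reduced, then these are positive. By Verma's
identities (see \cite{Verma}), the product
$\theta_{w'}=e_{i_k}^{m_k}\cdots e_{i_1}^{m_1}$ then depends only on $w'$.
Consequently, for any $w$ and any expression,
\begin{equation}\label{MFF}
\theta_{w'}\theta_w^{-1}=e_{i_k}^{m_k}\cdots e_{i_1}^{m_1}
\end{equation}
holds in the skew field of fractions of the enveloping algebra, compare with
\cite{MFF}.

We write $w\to w'$ if $w'=s_\beta w$ for a positive root $\beta$ and
$\ell(w')=\ell(w)+1$. In this case, $w\rho-w'\rho$ is a positive integer
multiple of $\beta$, and \eqref{MFF} lies in the enveloping algebra. By
\cite{BGG}, there are signs $\epsilon(w,w')=\pm1$ such that
\begin{equation}\label{signs}
\textstyle\sum_{w\to w'\to w''}\epsilon(w,w')\epsilon(w',w'')=0
\quad\text{for all } w,w''\in W.
\end{equation}
For any integral weight $\mu$, the \textit{BGG complex} has the bundle
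$\bigoplus_{\ell(w)=q}E_{\mu-w\cdot\lambda}$ in degree $q$, and the
components of its differential are
$\epsilon(w,w')\theta_{w'}\theta_w^{-1}$. It is a compression of the
Dolbeault complex with values in $E_\mu\otimes\mathbb V^\lambda$.

\subsection{Interpolating between relative BGG complexes}\label{2.3}
A subset $I\subset\{1,\dots,r\}$ determines a parabolic subgroup
$P_I\supset B$ and a subgroup $W_I\subset W$. If one keeps only the arrows
which stay in a coset $W_Iw$, then the BGG complex splits into relative BGG
complexes along the fibers of $X\to G/P_I$, compare with Section 5.3 of
\cite{CS}. These are exactly the arrows for which $w\rho-w'\rho$ is a
combination of the $\alpha_i$ with $i\in I$.

This suggests the following family. For $t\in[0,\infty)^r$ and
$\nu=\sum n_i\alpha_i$ with integers $n_i\geq0$, put
$t^\nu=t_1^{n_1}\cdots t_r^{n_r}$. On the space $\C[W]$ with orthonormal
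basis $\{\delta_w\}$, define
\begin{equation}\label{dt}
d(t)\delta_w=\textstyle\sum_{w\to w'}\epsilon(w,w')\,
t^{w\rho-w'\rho}\,\delta_{w'}.
\end{equation}
If $I$ is the set of those $i$ for which $t_i\neq0$, then the non--zero
entries of $d(t)$ are the arrows of the relative complexes for $P_I$.

\begin{prop}\label{prop2.3}
We have $d(t)^2=0$ for all $t$. For $t\neq0$, the complex $(\C[W],d(t))$ is
exact, so $d(t)+d(t)^*$ is invertible.
\end{prop}
\begin{proof}
All paths $w\to w'\to w''$ contribute the same monomial $t^{w\rho-w''\rho}$,
so $d(t)^2=0$ follows from \eqref{signs}.

If $t$ is the $i$th unit vector, then only the arrows $w\to s_iw$ survive.
These split $W$ into pairs, so the complex is exact. Since exactness is an
open condition on finite dimensional complexes, it also holds for all $t$
close to this unit vector.

Now assume only that $t_i\neq0$. For $a\in(0,\infty)^r$, conjugation by the
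diagonal map $\delta_w\mapsto a^{\rho-w\rho}\delta_w$ turns $d(t)$ into
$d(a_1t_1,\dots,a_rt_r)$. We can choose $a$ such that this point is
arbitrarily close to the $i$th unit vector, and the result follows.
\end{proof}

\subsection{Phases of root vectors}\label{2.4}
Let $\Phi_i$ be the partial isometry in the polar decomposition of $e_i$ on
$L^2(K)$. It maps $H_\mu$ to $H_{\mu+\alpha_i}$. For $m>0$, we write
$\Phi_i^{-m}$ for $(\Phi_i^*)^m$. We need two classical facts on the unitary
principal series.
\begin{itemize}
\item If $\mu$ is regular, then $H_\mu$ is irreducible, see \cite{Bruhat}.
\item For $m=-\langle\mu,\alpha_i^\vee\rangle$, the map
$\Phi_i^m:H_\mu\to H_{s_i\mu}$ is a unitary intertwiner for $G$. This is a
case of the formulae in \cite{Duflo}, see also \cite{Yuncken}.
\end{itemize}

For each arrow $w\to w'=s_\beta w$, we fix an expression
$s_\beta=s_{i_k}\cdots s_{i_1}$ which uses only simple roots that occur in
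$\beta$. With the exponents \eqref{exponents}, we put
\begin{equation}\label{Phiww}
\Phi_{w',w}=\Phi_{i_k}^{m_k}\cdots\Phi_{i_1}^{m_1}:
H_{\mu-w\cdot\lambda}\to H_{\mu-w'\cdot\lambda}.
\end{equation}
Thus each root vector in the BGG operator \eqref{MFF} is replaced by its
phase. The expression does not depend on $\mu$. For $\mu=-\rho$, the spaces
involved are the $H_{-w\Lambda}$.

\begin{lemma}\label{lemma2.4}
There are unitary intertwiners $U_w:H_{-\Lambda}\to H_{-w\Lambda}$ such that,
for $\mu=-\rho$, we have $\Phi_{w',w}=U_{w'}U_w^{-1}$ for all arrows.
\end{lemma}
\begin{proof}
Choose a reduced expression for $w$ and define $U_w$ by replacing each $e_i$
in $\theta_w$ by $\Phi_i$. This is a unitary intertwiner, so by
irreducibility another reduced expression changes it by a scalar of modulus
one.

Let $v$ be a lowest weight vector in the representation $V$ with lowest
weight $-\Lambda$. When we apply the factors $\Phi_i^m$ of $U_w$ to $v$, each
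of them acts on an extremal weight vector. Such a vector lies in a single
irreducible representation of $K_i$, where $\Phi_i^m$ acts on it as a
positive multiple of $e_i^m$. Hence $U_wv$ is a positive multiple of
$\theta_wv$, so $U_w$ is independent of the reduced expression. This implies
$U_{s_iw}U_w^{-1}=\Phi_i^{m}$ with
$m=\langle w\Lambda,\alpha_i^\vee\rangle$ for all $w$ and $i$, which proves
the claim.
\end{proof}

\section{Operators along the fibrations}\label{3}
The operator $\Phi_j$ is a singular integral along the fibers of $p_j$. We
have to control its effect on regularity along the fibers of $p_i$ for
$i\neq j$. We do this first on the open cell, where the two directions can
be rescaled independently. In this section, $C$ denotes constants which may
change from line to line.

\subsection{A smoothing lemma}\label{3.1}
Let $N$ be the unipotent subgroup opposite to $N_+$ and let $x_i:\C\to N$ be
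the root subgroup for $-\alpha_i$. Let $N_{ij}$ be the subgroup generated by
$x_i$ and $x_j$, and put $|n|=\|\log n\|$ for some norm on the Lie algebra
of $N$. Let $R$ be the right regular representation on $L^2(N)$. For a
compactly supported function or distribution $\varphi$ on $\C$, put
$R_i(\varphi)=\int\varphi(z)R(x_i(z))\,dz$.

Conjugation by a suitable element of $A$ rescales the argument of one of the
$x_i$ by any given positive factor and fixes the others. This automorphism
is implemented by a unitary operator on $L^2(N)$. We refer to it as
\textit{rescaling $x_i$}.

\begin{lemma}\label{lemma3.1}
There is an $\varepsilon>0$ with the following property. Let $i\neq j$ and
let $\varphi,\psi$ be $C^1$--functions supported in a disc. Then
$S=R_j(\psi)R_i(\varphi)$ satisfies
$$
\|(R(n)-1)S\|\leq C|n|^\varepsilon\quad\text{for all } n\in N_{ij},
$$
where $C$ depends only on the disc and on bounds for the $C^1$--norms.
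\end{lemma}
\begin{proof}
We may assume $0<|n|\leq1$. Put $Q=R(n)-1$. For any bounded operator $S'$,
we have $\|QS'\|^2=\|QS'S'^*Q^*\|\leq2\|QS'S'^*\|$. Iterating this, we see
that it suffices to prove the estimate for $(SS^*)^m$, where $m$ is a fixed
power of two.

This operator is the integral of $R$ against the measure
$\sigma=\Psi_*(a\,dz)$. Here $a$ is a compactly supported $C^1$--function on
$\C^{4m}$, and $\Psi:\C^{4m}\to N_{ij}$ is a product of copies of $x_i$ and
$x_j$. For large $m$, the polynomial map $\Psi$ is dominant. Hence its real
Jacobian with respect to a right invariant frame has a maximal minor $J$
which is a non--zero polynomial. Let $Y$ be the right invariant vector field
generated by $\log n/|n|$. By Cramer's rule, there is a polynomial vector
field $\xi$ with $T\Psi\cdot\xi=J\,Y\circ\Psi$, whose coefficients are
bounded uniformly in $n$.

For $0<\eta\leq1$, we use a smooth function of $J/\eta$ to write
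$a=a_1+a_2$, where $|J|\leq2\eta$ on $\supp a_1$ and $|J|\geq\eta$ on
$\supp a_2$. The sublevel estimate for polynomials gives
$\|a_1\|_{L^1}\leq C\eta^c$ for some $c>0$. Integration by parts shows that
the derivative of $\Psi_*(a_2\,dz)$ along $Y$ has total mass at most
$\|\operatorname{div}(a_2\xi/J)\|_{L^1}\leq C\eta^{-2}$. So $\sigma$ differs
from its left translate by $n$ by a measure of total mass at most
$C(\eta^c+|n|\eta^{-2})$. This bounds $\|Q(SS^*)^m\|$, and we take
$\eta=|n|^{1/3}$.
\end{proof}

\subsection{Singular integrals along a root subgroup}\label{3.2}
Let $Z_i$ be the normal operator defined by
$R(x_i(z))=\exp(\sqrt{-1}\operatorname{Re}(\bar zZ_i))$, and let
$\mathcal W_i^s\subset L^2(N)$ be the domain of $|Z_i|^s$. By a
\textit{singular kernel} we mean a distribution on $\C$ with support in a
fixed disc, whose Fourier transform is a symbol of order zero and type
$(1,0)$. We use the symbol seminorms on the space of these kernels.

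\begin{prop}\label{prop3.2}
There is an $s\in(0,1)$ such that for $i\neq j$ and any singular kernel $k$,
the operator $R_j(k)$ is bounded on $\mathcal W_i^s$. The bound is uniform
for $k$ in a bounded set.
\end{prop}
\begin{proof}
Choose test functions $\chi$ and $\psi$ with $\chi=1$ near $\{0\}\cup\supp k$
and $\int\psi=1$. Put $\chi_l(z)=\chi(2^lz)$, $\psi_l(z)=4^l\psi(2^lz)$ and
$c_l=\langle k,\chi_l\rangle$, and define
$$
k_0=c_0\psi_0,\qquad
k_l=k(\chi_{l-1}-\chi_l)-c_{l-1}\psi_{l-1}+c_l\psi_l\quad(l\geq1).
$$
The symbol estimates imply that the $c_l$ are bounded and that
$|\partial^\alpha k(z)|\leq C|z|^{-2-|\alpha|}$. Hence the functions
$4^{-l}k_l(2^{-l}z)$ are supported in a fixed disc and bounded in $C^1$.
Moreover, $\int k_l=0$ for $l\geq1$, and $\sum k_l=k$ in the sense of
distributions.

Fix a test function $\varphi$ whose Fourier transform has no zero on the
closed unit disc. For $h\in\C$ with $|h|\leq1$, put
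$$
Q=R(x_i(h))-1,\qquad S_l=R_j(k_l),\qquad P=R_i(\varphi),\qquad T_l=QS_lP.
$$
Rescaling $x_j$ by $2^l$ does not change $Q$ and $P$, so Lemma
\ref{lemma3.1} gives $\|T_l\|\leq C|h|^\varepsilon$.

Next, let $l>l'$ and rescale $x_j$ by $2^{l'}$. Since $\int k_l=0$, both
$S_l$ and $S_l^*$ become integrals of operators $R(x_j(z))-1$ with
$|z|\leq C2^{l'-l}$ against measures of bounded mass. Applying Lemma
\ref{lemma3.1}, with $i$ and $j$ exchanged, to $PP^*S_{l'}^*$, we get
$$
\|T_lT_{l'}^*\|\leq4\|S_lPP^*S_{l'}^*\|\leq C2^{-\varepsilon(l-l')}.
$$
In $T_l^*T_{l'}=P^*S_l^*Q^*QS_{l'}P$, the factor $Q^*Q$ is a combination of
the operators $R(n)$ for $n=1$ and $n=x_i(\pm h)$. For these $n$, we have
$$
(R(x_j(z))-1)R(n)=R(n)\big(R(n^{-1}x_j(z)n)-1\big)
$$
and $|n^{-1}x_j(z)n|\leq C|z|$. So Lemma \ref{lemma3.1}, applied to
$S_{l'}P$, gives the same bound for $\|T_l^*T_{l'}\|$. Both norms are also at
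most $C|h|^{2\varepsilon}$, and hence at most
$C|h|^{\varepsilon}2^{-\varepsilon|l-l'|/2}$. The Cotlar--Stein lemma now
yields
\begin{equation}\label{hoelder}
\|(R(x_i(h))-1)R_j(k)P\|\leq C|h|^{\varepsilon/2}.
\end{equation}

Let $\Pi$ be the spectral measure of $|Z_i|$. By the choice of $\varphi$, the
projection $\Pi([0,1])$ is the product of $P$ with a bounded function of
$Z_i$. For $\tau\geq1$, the average of $1-R(x_i(h))$ over $|h|\leq1/\tau$ is
a function of $Z_i$ which is bounded away from zero on $|Z_i|\geq\tau$,
uniformly in $\tau$. Hence \eqref{hoelder} implies the case $\sigma=1$ of
$$
\|\Pi([\tau\sigma,\infty))\,R_j(k)\,\Pi([0,\sigma])\|
\leq C\tau^{-\varepsilon/2}.
$$
Rescaling $x_i$ does not change $R_j(k)$, so this holds for all $\sigma>0$.

Finally, put $\Pi_0=\Pi([0,1])$ and $\Pi_a=\Pi((2^{a-1},2^a])$ for $a\geq1$.
We may assume $\varepsilon\leq1$ and take $s=\varepsilon/4$. Since $R_j(k)$
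is bounded on $L^2(N)$, we obtain
$2^{s(a-b)}\|\Pi_aR_j(k)\Pi_b\|\leq C2^{-s|a-b|}$ for all $a$ and $b$. The
result follows from Schur's test.
\end{proof}

\subsection{Families of pseudodifferential operators}\label{3.3}
Fix a bi--invariant metric on $K$. Let $\Delta$ and $\Delta_i$ be the
non--negative Casimir operators of $K$ and $K_i$ for this metric, acting in
the right regular representation. They preserve each $H_\mu$, they satisfy
$0\leq\Delta_i\leq\Delta$, and $\Delta$ commutes with all $\Delta_i$ and
$\Phi_i$. The domain of $\Delta^{1/2}$ in $H_\mu$ is the first Sobolev space.
The domain of $\Delta_i^{1/2}$ consists of the sections whose first
derivatives along the fibers of $p_i$ are square integrable.

\begin{prop}\label{prop3.3}
Let $a:H_\mu\to H_\nu$ be a smooth family of pseudodifferential operators of
order zero and type $(1,0)$ along the fibers of $p_j$. For $i\neq j$ and $s$
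as in Proposition \ref{prop3.2}, $a$ is bounded between the domains of
$\Delta_i^{s/2}$. The bound is uniform on bounded sets of families.
\end{prop}
\begin{proof}
Any two points of $X$ lie in a common $K$--translate of the open cell
$N\subset X$. Using a sufficiently fine partition of unity and the
$K$--invariance of $\Delta_i$, it thus suffices to consider $\phi a\phi'$ for
$\phi,\phi'\in C_c^\infty(N)$.

We trivialize the line bundles over $N$. The fibers of $p_i$ meet $N$ in the
cosets $nx_i(\C)$. Hence multiplication by a function in $C_c^\infty(N)$ is
bounded in both directions between $\mathcal W_i^1$ and the domain of
$\Delta_i^{1/2}$. By interpolation, the same holds for $\mathcal W_i^s$ and
the domain of $\Delta_i^{s/2}$. So we have to bound $\phi a\phi'$ on
$\mathcal W_i^s$.

This operator has the form $u\mapsto\int k(n,z)u(nx_j(z))\,dz$, where
$n\mapsto k(n,\cdot)$ is a smooth, compactly supported map with values in
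singular kernels. Expanding in a Fourier series in exponential coordinates
for $n$ and multiplying by a cutoff function, we can write it as
$\sum_m\phi_mR_j(k_m)$. Here the $C^1$--norms of the $\phi_m$ grow
polynomially, while the $k_m$ decrease rapidly in each seminorm. Thus
Proposition \ref{prop3.2} implies the claim.
\end{proof}

Local sections of $K\to K/K_jT=G/P_j$ give trivializations of $p_j$ in which
$e_j$ and $\Delta_j$ are constant families of elliptic operators on $\C P^1$.
Hence $\Phi_j$ and $\Phi_j^*$ are families of order zero on each $H_\mu$. By
the functional calculus of \cite{Strichartz}, the same is true for
$b(\Delta_j^{1/2})$ if $b$ is a symbol of order zero on $\mathbb R$, and
bounded sets of symbols give bounded sets of families.

\subsection{Tame and negligible operators}\label{3.4}
We now pass to logarithms and put
$$
L=\log(2+\Delta),\qquad L_i=\log(2+\Delta_i),\qquad M_i=L_iL^{-1}.
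$$
Then $0\leq M_i\leq1$, and $L^{-1}$ is compact on each $H_\mu$. The
$K$--finite vectors form a common core for $L$ and the $L_i$, and commutators
with these operators can be computed as forms on this core.

\begin{definition}\label{def3.4}
A bounded operator $a:H_\mu\to H_\nu$ is called \textit{tame} if $[L,a]$ and
all $[L_i,a]$ are bounded. It is called \textit{negligible} if $La$ and $aL$
are bounded. We write $a\equiv b$ if $a-b$ is negligible, and we use the same
terms for finite matrices of operators.
\end{definition}

Products and adjoints of tame operators are tame. Negligible operators are
compact. They remain negligible under adjoints and, since
$Lab=[L,a]b+aLb$, under composition with tame operators on either side.

\begin{lemma}\label{lemma3.4}
Multiplications by smooth sections and the operators $\pi(g)$, $\Phi_j$ and
$M_j$ are tame. The bounds for $\pi(g)$ are locally uniform in $g$.
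\end{lemma}
\begin{proof}
Suppose that $a$ and $a^*$ are bounded on the domain of $e^{cL_i}$ for some
$c>0$. By the three lines theorem, applied to matrix coefficients between
$K$--finite vectors, $e^{\zeta L_i}ae^{-\zeta L_i}$ is then uniformly bounded
for $|\operatorname{Re}\zeta|\leq c$. Cauchy's estimate at $\zeta=0$ gives a
bound for $[L_i,a]$. The same argument works for $L$.

Multiplications and the $\pi(g)$ are smooth bundle maps which preserve each
fibration $p_i$, so this criterion applies to them with $c=1/2$. The
operators $\Phi_j$ and $M_j$ commute with $L$ and $L_j$, so it remains to
consider $L_i$ for $i\neq j$. For $\Phi_j$, the criterion applies by
Proposition \ref{prop3.3}.

To treat $M_j$, choose $\chi\in C_c^\infty(\mathbb R)$ with $\chi(x)=x$ on
$[0,1]$. The functions $\chi(\log(2+x^2)/\tau)$ with $\tau\geq\log2$ form a
bounded set of symbols of order zero. By Proposition \ref{prop3.3} and the
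criterion, $\|[L_i,\chi(L_j/\tau)]\|$ is bounded independently of $\tau$. The
eigenspace of $L$ with eigenvalue $\tau$ is invariant under $L_i$ and $L_j$,
and on it $M_j=\chi(L_j/\tau)$. Hence $[L_i,M_j]$ is bounded.
\end{proof}

\subsection{The logarithmic weights}\label{3.5}
The next result shows that the $M_i$ can play the role of the parameters
$t_i$ from Section \ref{2.3}.

\begin{thm}\label{thm3.5}
(1) For any tame operator $a$, we have $[M_i,a]\equiv0$. In particular,
$[M_i,M_j]\equiv0$.

(2) For any smooth section $f$ of a bundle $E_\nu$, we have
$M_i[\Phi_i,f]\equiv0$ and $M_i[\Phi_i^*,f]\equiv0$.

(3) There is a constant $c>0$ such that $M_1+\dots+M_r\geq c$.
\end{thm}
\begin{proof}
(1) From $L_i=M_iL$ we get $[M_i,a]L=[L_i,a]-M_i[L,a]$, which is bounded.
Applying this to $a^*$ shows that $L[M_i,a]$ is bounded, too.

(2) The commutator $[\Phi_i,f]$ is a family of order $-1$ along the fibers of
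$p_i$. Hence $LM_i[\Phi_i,f]=L_i[\Phi_i,f]$ is bounded. Since $M_i[\Phi_i,f]$
is tame, this shows that it is negligible. The argument for $\Phi_i^*$ is the
same.

(3) We have to prove a uniform bound on the irreducible representations $V$
of $K$. Let $\tau$ be the eigenvalue of $L$ on $V$. Since
$M_i\geq\log2/\tau$, we only have to consider large $\tau$.

Write $|k|$ for the distance to the identity in $K$ or in $K_i$. The Lie
algebras of the $K_i$ generate the one of $K$. So the usual construction with
group commutators (see Chapter 2 of \cite{Montgomery}) gives an integer $m$
such that each $k\in K$ close to the identity is a product of at most $m$
elements of the groups $K_i$, each of size at most $C|k|^{1/m}$. Put
$\eta=(8m)^{-2}$.

Suppose that $v\in V$ is a unit vector with
$\sum\langle M_iv,v\rangle\leq\eta^2$. Then the component of $v$ in the
spectral subspace $M_i>\eta$ has norm at most $\sqrt\eta$. On the
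complementary subspace, $\Delta_i\leq e^{\eta\tau}$. Hence
$$
\|kv-v\|\leq2\sqrt\eta+|k|e^{\eta\tau/2}\quad\text{for }k\in K_i.
$$
For $k\in K$ with $|k|\leq e^{-\tau/4}$ and large $\tau$, we conclude that
$$
\|kv-v\|\leq2m\sqrt\eta+Cme^{\eta\tau/2-\tau/(4m)}\leq\tfrac12.
$$
Choose a smooth function $\varphi\geq0$ of integral one, supported in this
ball, such that $\|\Delta\varphi\|_{L^1}\leq Ce^{\tau/2}$. Then
$v'=\int\varphi(k)kv\,dk$ has norm at least $1/2$. On the other hand,
$(e^\tau-2)\|v'\|=\|\Delta v'\|\leq Ce^{\tau/2}$. This is impossible for
large $\tau$, so $\sum M_i\geq\eta^2$ on $V$ for all large $\tau$.
\end{proof}

\section{The normalized BGG complex}\label{4}
We now combine the phases from Section \ref{2.4} with the family from Section
\ref{2.3}, evaluated at the operators $M_i$.

\subsection{The equivariant cycle}\label{4.1}
Recall that an even $G$--equivariant Fredholm module over $C(X)$ consists of
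a $\mathbb Z_2$--graded Hilbert space with covariant representations of $G$
and $C(X)$, and an odd self--adjoint operator $F$. One requires that $F^2-1$,
$[F,f]$ and $\pi(g)F\pi(g)^{-1}-F$ are compact, and that the last operator is
norm continuous in $g$. Such a module defines a class in $KK^G(C(X),\C)$.

\begin{definition}\label{def4.1}
For a dominant integral weight $\lambda$ and an integral weight $\mu$, put
$\cH_{\mu}=\bigoplus_{w\in W}H_{\mu-w\cdot\lambda}$, graded by the parity of
$\ell(w)$. The \textit{normalized BGG differential} is the operator
$$
\sfd_\mu=\sum_{w\to w'}\epsilon(w,w')\,M^{w\rho-w'\rho}\,\Phi_{w',w}
$$
on $\cH_\mu$, where $M^{\sum n_i\alpha_i}=M_1^{n_1}\cdots M_r^{n_r}$. Further,
we put
$$
D_\mu=\log(2+\Delta)\,(\sfd_\mu+\sfd_\mu^*).
$$
\end{definition}

Observe that $D_\mu$ commutes with $K$. On each summand $V^*\otimes V$ of
\eqref{PW}, it acts by a finite matrix on the weight spaces of $V$.

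\begin{thm}\label{thm4.1}
Let $G$ be any simply connected complex semisimple Lie group, and let
$\lambda$ and $\mu$ be as in Definition \ref{def4.1}.

(1) The operator $\sfd_\mu^2$ is negligible and $\sfd_\mu+\sfd_\mu^*$ is
Fredholm.

(2) The operator $D_\mu$ is odd and self--adjoint on the domain of $L$, and
$e^{-t|D_\mu|}$ is of trace class for large $t$. For $f\in C^\infty(X)$ and
$g\in G$, the operators $f$ and $\pi(g)$ preserve this domain, and
$$
[D_\mu,f]\qquad\text{and}\qquad \pi(g)D_\mu\pi(g)^{-1}-D_\mu
$$
are bounded, locally uniformly in $g$.

(3) Putting $F_\mu=\sgn(D_\mu)$, we obtain a $G$--equivariant Fredholm module
$(\cH_\mu,F_\mu)$ over $C(X)$.
\end{thm}
\begin{proof}
By Lemma \ref{lemma3.4}, all factors in the following computations are tame,
so congruences may be multiplied. We first claim that for any smooth section
$f$ of $E_\nu$,
\begin{equation}\label{df}
\sfd_{\mu+\nu}f\equiv f\sfd_\mu
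\qquad\text{and}\qquad
\sfd_{\mu+\nu}^*f\equiv f\sfd_\mu^*.
\end{equation}
Consider the summand for an arrow $w\to w'=s_\beta w$. By part (1) of Theorem
\ref{thm3.5}, the factors $M_i$ can be moved freely modulo negligible
operators. The commutator of $f$ with the word \eqref{Phiww} is a sum of
terms, each containing a factor $[\Phi_i,f]$ or $[\Phi_i^*,f]$ for which
$\alpha_i$ occurs in $\beta$. For such $i$, the monomial $M^{w\rho-w'\rho}$
contains $M_i$, so the term is negligible by part (2) of Theorem
\ref{thm3.5}. This proves the first congruence. The second follows by
applying it to $\bar f$ and taking adjoints.

Next, we consider the case $\mu=-\rho$. The intertwiners from Lemma
\ref{lemma2.4} are tame, and they identify $\cH_{-\rho}$ with
$H_{-\Lambda}\otimes\C[W]$ in such a way that $G$ acts on the first factor.
Since $U_w^{-1}M_iU_w\equiv M_i$, this identification gives
\begin{equation}\label{dM}
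\sfd_{-\rho}\equiv d(M_1,\dots,M_r),
\end{equation}
where $d$ is the family \eqref{dt}. By part (1) of Theorem \ref{thm3.5}, it
follows that $\sfd_{-\rho}$ and its adjoint commute with each $\pi(g)$ modulo
negligible operators. Likewise, $d(t)^2=0$ implies $\sfd_{-\rho}^2\equiv0$.

The images of the $M_i$ in the Calkin algebra of $H_{-\Lambda}$ commute. By
part (3) of Theorem \ref{thm3.5}, their joint spectrum is contained in
$[0,1]^r\setminus\{0\}$. By Proposition \ref{prop2.3}, $d(t)+d(t)^*$ is
invertible on this set. Hence \eqref{dM} shows that
$\sfd_{-\rho}+\sfd_{-\rho}^*$ is Fredholm.

For general $\mu$, choose finitely many smooth sections $f_a$ of
$E_{\mu+\rho}$ such that $\sum|f_a|^2=1$. Then \eqref{df} gives
$\sfd_\mu^2\equiv\sum f_a\sfd_{-\rho}^2\bar f_a\equiv0$ and
$$
(\sfd_\mu+\sfd_\mu^*)^2\equiv
\textstyle\sum_a f_a(\sfd_{-\rho}+\sfd_{-\rho}^*)^2\bar f_a .
$$
In the Calkin algebra, the right hand side is bounded below by a positive
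constant. This completes the proof of (1).

On $\cH_\mu$, we can write $\pi(g)=\sum_a(g\cdot f_a)\pi(g)\bar f_a$, where
the middle factor acts on $\cH_{-\rho}$. Putting $b=\sfd_\mu+\sfd_\mu^*$, we
thus conclude from \eqref{df} and the case $\mu=-\rho$ that
\begin{equation}\label{comm}
[b,a]\equiv0\quad\text{for }a=f\in C^\infty(X)\text{ and for }a=\pi(g).
\end{equation}
All bounds involved here are locally uniform in $g$.

Now $b$ commutes with $L$, its kernel is finite dimensional, and $|b|\geq c$
for some $c>0$ on the orthogonal complement of the kernel. Hence $D_\mu=Lb$ is
self--adjoint on the domain of $L$. Away from the kernel, we have
$e^{-t|D_\mu|}\leq(2+\Delta)^{-ct}$, and this is of trace class for large $t$.
Tame operators preserve the domain of $L$, and for $a$ as in \eqref{comm},
$$
[D_\mu,a]=[L,a]b+L[b,a]
$$
is bounded. Thus we have proved (2).

Finally, $F_\mu=\sgn(b)$, so $F_\mu^2-1$ has finite rank. Since zero is not an
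accumulation point of the spectrum of $b$, we can write $F_\mu$ as a contour
integral of resolvents of $b$. These commute with $L$, so \eqref{comm} implies
$[F_\mu,a]\equiv0$ with locally uniform bounds. This gives the required
compactness, which extends from $C^\infty(X)$ to $C(X)$ by density. A set of
operators $a'$ for which $La'$ and $a'L$ are uniformly bounded is precompact
in norm. Hence the strongly continuous map
$g\mapsto\pi(g)F_\mu\pi(g)^{-1}-F_\mu$ is norm continuous, and (3) follows.
\end{proof}

\subsection{The class of the BGG complex}\label{4.2}
We need the following results of Kasparov, see Section 5 of \cite{Kas88}. The
element $\gamma\in KK^G(\C,\C)$ is an idempotent whose restriction to any
connected amenable subgroup equals $1$. For separable $G$--algebras $A_1$ and
$A_2$, restriction to $K$ maps $\gamma\cdot KK^G(A_1,A_2)$ isomorphically
onto $KK^K(A_1,A_2)$.

Since $B$ is amenable, induction from $B$ shows that $\gamma$ acts as the
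identity on $KK^G(C(X),\C)$. Hence restriction defines an isomorphism
\begin{equation}\label{res}
KK^G(C(X),\C)\cong KK^K(C(X),\C).
\end{equation}

\begin{thm}\label{thm4.2}
(1) The class of $(\cH_\mu,F_\mu)$ is the unique element of $KK^G(C(X),\C)$
which restricts to the $K$--equivariant class of the Dolbeault complex with
values in $E_\mu\otimes\mathbb V^\lambda$.

(2) For $\lambda=\mu=0$, forgetting the action of $C(X)$ gives
$$
\gamma=\Big[\textstyle\bigoplus_{w\in W}H_{\rho-w\rho},\ \sgn(D_0)\Big]
\in KK^G(\C,\C).
$$
\end{thm}
\begin{proof}
(1) The manifold $X$ is compact and complex, so Poincar\'e duality identifies
$KK^K(C(X),\C)$ with $K_K(X)=R(T)$. The pairing of $x\in R(T)$ with the line
bundle $E_\nu$ then is the holomorphic induction of $xe^\nu$ to $R(K)$. If
$x\neq0$ and $\nu$ is sufficiently dominant, this is non--zero by the
Borel--Weil theorem. So a class is determined by its pairings with the
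$E_\nu$.

The congruences \eqref{df} imply that $F_{\mu+\nu}f-fF_\mu$ is compact for
all sections $f$ of $E_\nu$. This is the connection condition for the
Kasparov product. Hence the pairing of our class with $E_\nu$ is the
$K$--equivariant index of $F_{\mu+\nu}$. The isotypic components of
$\cH_{\mu+\nu}$ are finite dimensional, so by \eqref{PW} the multiplicity of
$V^*$ in this index is
$$
\textstyle\sum_{w\in W}(-1)^{\ell(w)}\dim V_{\mu+\nu-w\cdot\lambda}.
$$
Let $\mathfrak n_+$ be the Lie algebra of $N_+$. By Weyl's character formula
for $\mathbb V^\lambda$, this number equals
$$
\textstyle\sum_q(-1)^q\dim\big(V\otimes\mathbb V^\lambda\otimes
\bigwedge^q\mathfrak n_+^*\big)_{\mu+\nu}.
$$
But this is the multiplicity of $V^*$ in the index of the Dolbeault complex
with values in $E_{\mu+\nu}\otimes\mathbb V^\lambda$. Together with
\eqref{res}, this proves (1).

(2) Let $x\in KK^G(\C,\C)$ be the class on the right hand side. Since it
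comes from $KK^G(C(X),\C)$, we have $\gamma x=x$. By (1), its restriction to
$K$ is the Euler characteristic of the sheaf of holomorphic functions on $X$,
which is the trivial representation. As $\gamma$ has the same two properties,
we get $x=\gamma$.
\end{proof}

Since the $E_\mu$ form a basis of $K_K(X)$, part (1) also shows that the
classes obtained for $\lambda=0$ form a $\mathbb Z$--basis of
$KK^G(C(X),\C)$.

\section{Examples and Applications}\label{5}
We first compare our operator with the known cases. Then we give two kinds of
applications, which come from restricting to subgroups and from forming
families.

\subsection{Groups of low rank}\label{5.1}
For $G=SL(2,\C)$ we have $M_1=1$. Hence for $\lambda=\mu=0$, the differential
is the phase of $\bar\partial$ on the Riemann sphere, and we recover the
classical model for $\gamma$.

For $G=SL(3,\C)$ and $\lambda=0$, there are eight arrows. Four of them are
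listed below, up to signs, and the others are obtained by exchanging the
indices.
$$
\begin{array}{c|c|c}
\text{arrow}&\text{BGG operator}&\text{normalized operator}\\ \hline
1\to s_1 & e_1 & M_1\Phi_1\\
s_2\to s_1s_2 & e_1^2 & M_1^2\Phi_1^2\\
s_1\to s_1s_2 & e_1^2e_2e_1^{-1}=2e_1e_2-e_2e_1 &
M_1M_2\Phi_1^2\Phi_2\Phi_1^*\\
s_2s_1\to s_1s_2s_1 & e_1 & M_1\Phi_1
\end{array}
$$
The underlying Hilbert space is the one used in \cite{Yuncken}, up to
conventions. The monomials in $M_1$ and $M_2$ take the place of the operator
partition of unity in that article.

\subsection{Subgroups and crossed products}\label{5.2}
The $\gamma$--element of $G$ restricts to the $\gamma$--element of any closed
subgroup. Moreover, every connected linear real semisimple group is a closed
subgroup of some $SL(n,\C)$. So Theorems \ref{thm4.1} and \ref{thm4.2}
immediately imply the following.

\begin{cor}\label{cor5.2}
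Let $\Gamma\subset G$ be a closed subgroup and put $\lambda=\mu=0$.

(1) The module $(\cH_0,F_0)$ represents the $\gamma$--element of $\Gamma$. In
particular, for each connected linear real semisimple group, $\gamma$ is
represented by a normalized BGG complex.

(2) If $\Gamma$ is discrete, then $(\cH_0,D_0)$ is an even spectral triple
over the algebraic crossed product $C^\infty(X)\rtimes\Gamma$, for which
$e^{-t|D_0|}$ is of trace class for large $t$. It represents the equivariant
Dolbeault class, and its pairing with the unit equals one.
\end{cor}

\begin{remark}\label{rem5.2}
The eigenvalues of $D_\mu$ grow logarithmically, and this cannot be improved
to growth like a power. The $H_\mu$ are induced from an amenable subgroup, so
they restrict to representations of $C^*_r(\Gamma)$ for any discrete
subgroup $\Gamma$. Take $\Gamma$ to be a non--abelian free group. By
\cite{Connes}, the reduced $C^*$--algebra of a non--amenable group admits no
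finitely summable spectral triple.
\end{remark}

\subsection{Relative BGG complexes on correspondence spaces}\label{5.3}
Let $(\mathcal G\to Y,\omega)$ be a parabolic geometry of type $(\tilde G,P)$
on a compact manifold, with no restriction on the curvature. For a parabolic
subgroup $Q\subset P$, the correspondence space $\mathcal CY=\mathcal G/Q$
fibers over $Y$. As shown in Section 4.6 of \cite{CS}, the relative BGG
sequences along these fibers are complexes.

Assume that $P/Q$ is the full flag manifold $X$ of a complex semisimple group
$G$, and that $P$ acts on it through a homomorphism to the adjoint group
$G/Z$. This holds whenever $\tilde G$ is complex, $Q$ is a Borel subgroup and
$P\neq Q$. Hence it covers all fibrations $\tilde G/Q\to\tilde G/P$ of this
kind as well as almost c--projective structures. It also holds for the bundle
of null directions of an oriented and time oriented Lorentzian conformal
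four--manifold.

For $\lambda=\mu=0$, the center $Z$ acts trivially on $\cH_0$, so there is an
associated bundle of Hilbert spaces over $Y$. Choose a reduction of the
principal bundle $\mathcal G\times_P(G/Z)$ to $K/Z$. Since $F_0$ commutes with
$K$, it then defines an operator on the Hilbert $C(Y)$--module of continuous
sections.

\begin{prop}\label{prop5.3}
Let $\Gamma$ be a second countable locally compact group which acts
continuously by automorphisms of the geometry. Then the normalized BGG
complexes along the fibers define a class in
$KK^\Gamma(C(\mathcal CY),C(Y))$, which does not depend on the reduction.
\end{prop}
\begin{proof}
We use local trivializations which are compatible with the reduction, so the
operator is given by $F_0$ in each fiber. A function on $\mathcal CY$ becomes
a continuous family of elements of $C(X)$. An automorphism $\phi$ acts by
operators $\pi(g(\phi,y))$, where $g(\phi,y)\in G/Z$ is continuous in both
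variables. By part (3) of Theorem \ref{thm4.1}, all defects in the definition
of an equivariant Kasparov module are thus norm continuous families of
compact operators.

A change of reduction locally conjugates $F_0$ by a continuous family
$\pi(g(y))$. By the same result, this is a compact perturbation, so it does
not change the class.
\end{proof}

\end{document}
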